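\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{thmanti}{Theorem~\ref{thm:antipodal}}
\newtheorem*{thmproper}{Theorem~\ref{thm:proper}}
\newtheorem*{corartin}{Corollary~\ref{cor:artin}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Mod}{Mod}
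\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\Aut}{Aut}

\title{Grothendieck pairs and antipodal braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the braid group on $n\ge 9$ strands has a finitely generated proper subgroup whose inclusion induces an isomorphism of profinite completions. Hence these groups are not Grothendieck rigid. Moreover, their finite quotients do not determine them even up to commensurability. The subgroup is built by tying braids on the sphere to their antipodal copies. Grothendieck rigidity also fails for the corresponding pure braid groups and for all irreducible spherical Artin groups of rank at least nine.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An inclusion $H\le G$ of finitely generated, residually finite groups is called a \emph{Grothendieck pair} if it induces an isomorphism $\widehat H\to\widehat G$ of profinite completions. The group $G$ is \emph{Grothendieck rigid} if this happens only for $H=G$. Grothendieck~\cite{Gr70} showed that the two groups in such a pair have equivalent categories of finite-dimensional representations, and he asked whether they must coincide when both are finitely presented.

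The first proper pairs were found by Platonov--Tavgen~\cite{PT86}, as fiber products in a direct product of two free groups. Bass--Lubotzky~\cite{BL00} used fiber products to obtain non-arithmetic superrigid groups, and Bridson--Grunewald~\cite{BG04} used them to answer Grothendieck's question in the negative. In these examples the larger group is a direct product.

For the groups of low-dimensional topology there are strong results in the opposite direction. Long--Reid~\cite{LR11} proved Grothendieck rigidity for closed geometric $3$-manifolds, and H.~Sun~\cite{Su23} proved it for all finitely generated $3$-manifold groups. Some Kleinian groups are even determined by their profinite completions among all finitely generated, residually finite groups~\cite{BMRS20}.

Let $B_n$ be the braid group on $n$ strands. The group $B_3$ is a knot group, so it is Grothendieck rigid. For $n\ge4$ the group $B_n$ is not subgroup separable~\cite{DM01}, and to our knowledge its Grothendieck rigidity has not been decided for any such $n$. Large braid groups do contain products of free groups, but a fiber product inside such a subgroup is far from being profinitely dense in $B_n$.

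In this paper, we decide the question for all $n\ge 9$.

\begin{thmmain}
For every $n\ge9$, the braid group $B_n$ has a finitely generated subgroup $H_n$ of infinite index such that $\widehat{H_n}\to\widehat{B_n}$ is an isomorphism. No finite-index subgroup of $B_n$ embeds in $H_n$.
\end{thmmain}

In particular, $B_n$ has the same finite quotients as a finitely generated linear group that is not commensurable with it. Groups with infinite center can fail to be profinitely rigid because the central extension can be twisted, as in Hempel's Seifert fibered examples~\cite{He14}. Those examples are commensurable with each other, so Theorem~\ref{thm:main} describes a different phenomenon.

The subgroups $H_n$ come from an antipodal construction. Place $2m$ punctures on the sphere, symmetrically under the antipodal map $\iota$. Let $\Gamma$ be the mapping class group of the punctured sphere. We work in a central extension $E$ of $\Gamma$, which is a quotient of $B_{2m}$ and contains $B_{2m-1}$ with finite index. We fix a finite family of discs $Y$ with $Y\cap\iota Y=\emptyset$. To a normal subgroup $N$ of a smaller braid group $B_k$ we associate the \emph{antipodal subgroup} $H(N)\le E$. It is generated by the copies of $N$ inside these discs, and by the products of a degree-zero braid in $Y$ with its antipodal copy in $\iota Y$ (Definition~\ref{def:H}).

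Call a subgroup of $B_k$ \emph{mirror-invariant} if it is preserved by the automorphism that inverts the standard generators. The relevant \emph{density condition} on $N$ is the following.
\begin{itemize}
\item[(DC)] $N$ is the normal closure of a finite set, $B_k/N$ has no nontrivial finite quotient, and $N\cap[B_k,B_k]$ is mirror-invariant and equal to $[N,B_k]$.
\end{itemize}

\begin{thmanti}
Let $3\le k\le m-2$, and suppose that $N\lhd B_k$ satisfies \textup{(DC)}. Then $H(N)$ is finitely generated and $\widehat{H(N)}\to\widehat E$ is an isomorphism.
\end{thmanti}

To make $H(N)$ proper we impose a \emph{spinning condition}, which depends on a number $L>0$. Let $\cC_k$ denote the curve graph of the $k$-punctured disc.
\begin{itemize}
\item[(SC$_L$)] $N$ lies in a mirror-invariant normal subgroup $R$ of $B_k$, every nontrivial element of which moves every vertex of $\cC_k$ by at least $L$.
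\end{itemize}

\begin{thmproper}
Let $k\ge3$ and $m/2<k\le 2m/3$. There is $L>0$ such that, whenever $N\lhd B_k$ satisfies \textup{(SC$_L$)}, the image of $H(N)$ in $\Gamma$ is a proper subgroup.
\end{thmproper}

The two conditions can be met simultaneously (Theorem~\ref{thm:existence}). For this we use Higman's group~\cite{Hi51}, Hull's small cancellation theorem~\cite{Hu16}, and a long group-theoretic Dehn filling~\cite{DGO17,Su20}.

The proof of Theorem~\ref{thm:antipodal} rests on the mechanism of Platonov--Tavgen. On a pair of antipodal discs, $H(N)$ resembles a fiber product, so its finite quotients extend to the braid group of each disc. The new step is to glue these local extensions. This is possible because $\iota$ has no fixed point, so that all relations of $E$ can be checked on discs displaced by $\iota$. The proof of Theorem~\ref{thm:proper} uses the projection complexes of Bestvina--Bromberg--Fujiwara~\cite{BBF15} and the free product theorem of Clay--Mangahas--Margalit~\cite{CMM21}, applied to the punctured projective plane.

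\begin{remark}
The cases $4\le n\le8$ are left open. We do not claim that $H_n$ is finitely presented.
\end{remark}

Theorem~\ref{thm:main} passes to several related groups.

\begin{corartin}
The following groups are not Grothendieck rigid.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Finite-index subgroups of $B_n$ for $n\ge9$, including the pure braid groups.
\item Irreducible Artin groups of spherical type and rank at least $9$.
\end{enumerate}
\end{corartin}

\subsection*{Organization of the paper}
In Section~\ref{sec:pre}, we collect facts on profinite completions and define the group $E$.

In Section~\ref{sec:dense}, we construct normal subgroups satisfying (DC) and (SC$_L$).

In Sections~\ref{sec:antipodal} and~\ref{sec:proper}, we define the antipodal subgroup, compute its profinite completion, and show that it is proper.

In Section~\ref{sec:examples}, we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:artin}.

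\section{Preliminaries}\label{sec:pre}

\subsection{Profinite completion}

A subgroup of $G$ is \emph{dense} if it lies in no proper subgroup of finite index. A normal subgroup is dense exactly when the quotient has no nontrivial finite quotient. The equalizer of two homomorphisms to a finite group has finite index. Hence two such homomorphisms coincide as soon as they agree on a dense subgroup.

For $H\le G$, the map $\widehat H\to\widehat G$ is surjective if $H$ is dense. It is injective if every homomorphism from $H$ to a finite group extends to $G$.

\begin{lemma}\label{lem:permanence}
Let $H\le G$ be finitely generated groups such that $\widehat H\to\widehat G$ is an isomorphism. The following inclusions have the same properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $H\cap G_0\le G_0$, where $G_0\le G$ has finite index.
\item $q^{-1}(H)\le G_1$, where $q\colon G_1\to G$ is an epimorphism whose kernel $K$ is a nonabelian free group of finite rank.
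\end{enumerate}
\end{lemma}

\begin{proof}
Finite generation is clear in both cases. Part (1) holds because the profinite completion of a finite-index subgroup is its closure in the ambient completion.

For (2), put $H_1=q^{-1}(H)$. The sequence $\widehat K\to\widehat{H_1}\to\widehat H\to1$ is exact. Since $K$ is finitely generated and $\widehat K$ has trivial center, the sequence $1\to\widehat K\to\widehat{G_1}\to\widehat G\to1$ is exact as well~\cite{An74}. The first sequence maps to the second by isomorphisms on the outer terms. Thus $\widehat{H_1}\to\widehat{G_1}$ is an isomorphism.
\end{proof}

\subsection{Braids on the sphere}\label{subsec:E}

We refer to~\cite{FM12} for standard facts about braids and mapping classes. Write $\sigma_1,\dots,\sigma_{n-1}$ for the standard generators of $B_n$, and let $\deg\colon B_n\to\Z$ be the abelianization, with $\deg\sigma_i=1$. The center $Z(B_n)$ is infinite cyclic, and $\deg$ is injective on it. For $n\ge3$, the quotient $B_n/Z(B_n)$ is the stabilizer of a puncture in the mapping class group $\Mod(S_{0,n+1})$ of the $(n+1)$-punctured sphere.

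Let $m\ge3$. Let $p_1,\dots,p_{2m}$ be equally spaced points on the equator of $S^2$, with indices modulo $2m$. Then $\iota p_i=p_{i+m}$. Let $e_i$ be the equatorial arc from $p_i$ to $p_{i+1}$. Put
\[
\Sigma=S^2\setminus\{p_1,\dots,p_{2m}\},\qquad \Gamma=\Mod(\Sigma).
\]
We identify $\sigma_i$, for $i<2m$, with the half twist along $e_i$. By~\cite{FV62}, the spherical braid group $B_{2m}(S^2)$ is the quotient of $B_{2m}$ by the normal closure of
\[
w=\sigma_1\cdots\sigma_{2m-1}\,\sigma_{2m-1}\cdots\sigma_1.
\]
It maps onto $\Gamma$ with kernel of order two. Note that $w$ commutes in $B_{2m}$ with $\sigma_2,\dots,\sigma_{2m-1}$.

\begin{definition}
Let $E$ be the subgroup of $B_{2m}(S^2)\times\Z$ generated by the elements $(\sigma_i,1)$.
\end{definition}

A \emph{disc} will mean a closed disc in $S^2$ whose boundary misses the punctures. For a disc $Y$, let $B(Y)$ be its braid group, that is, the mapping class group of the punctured disc relative to $\partial Y$. The formula $b\mapsto(b,\deg b)$ defines a homomorphism $B(Y)\to E$, since every half twist is conjugate to $\sigma_1$. These homomorphisms are compatible with inclusions and isotopies of discs. Disjoint discs have commuting images.

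\begin{lemma}\label{lem:E}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The kernel of the epimorphism $B_{2m}\to E$ is the normal closure of $[w,\sigma_1]$. It is a nonabelian free group of finite rank.
\item If $Y$ contains at most $2m-1$ punctures, then $B(Y)\to E$ is injective. If $Y$ contains exactly $2m-1$ punctures, the image has finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
Killing $[w,\sigma_1]$ makes $w$ central. The resulting group maps onto $B_{2m}(S^2)$ with kernel $\langle w\rangle$. Since $\deg w\ne0$, it maps isomorphically onto $E$.

The kernel of $E\to\Gamma$ lies in $\Z/2\times\Z$, so each of its infinite subgroups has finite index. Let $K_0\le K$ be the kernels of $B_{2m}\to E$ and $B_{2m}\to\Gamma$. Then $Z=Z(B_{2m})$ lies in $K$ and meets $K_0$ trivially, so $K_0Z$ has finite index in $K$. By the Birman exact sequence, $K/Z\cong\pi_1\Sigma$. Therefore $K_0$ is isomorphic to a finite-index subgroup of $\pi_1\Sigma$. This proves (1).

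For (2), we may enlarge $Y$ so that it contains $2m-1$ punctures. Then $B(Y)\to\Gamma$ has finite-index image, and its kernel is the center of $B(Y)$. The degree shows that this center injects into the kernel of $E\to\Gamma$, where it has finite index. Both assertions follow.
\end{proof}

We will regard the groups $B(Y)$ in (2) as subgroups of $E$.

\section{Dense normal subgroups and Dehn filling}\label{sec:dense}

In this section, we show that (DC) and (SC$_L$) are compatible. We first state the two tools that we need.

Following Hull, a subgroup $S\le G$ is \emph{suitable} with respect to a possibly infinite generating set $\cA$ if:
\begin{itemize}
\item the Cayley graph of $(G,\cA)$ is hyperbolic and $G$ acts acylindrically on it;
\item the action of $S$ on this graph is non-elementary;
\item $S$ normalizes no nontrivial finite subgroup of $G$.
\end{itemize}
Whenever the first two properties hold, there is a unique maximal finite subgroup of $G$ normalized by $S$. A suitable subgroup contains a loxodromic element $g$ whose maximal virtually cyclic overgroup in $G$ is $\langle g\rangle$. For both facts, see~\cite[Section~5]{Hu16}.

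\begin{proposition}[{\cite[Theorem~7.1]{Hu16}}]\label{prop:hull}
Let $S\le G$ be suitable with respect to $\cA$. Given $t_1,\dots,t_s\in G$ and $\ell\ge1$, there are $u_1,\dots,u_s\in S$ such that the quotient map
\[
\gamma\colon G\to G/\langle\!\langle t_1^{-1}u_1,\dots,t_s^{-1}u_s\rangle\!\rangle
\]
is injective on the $\cA$-ball of radius $\ell$, and $\gamma(S)$ is suitable with respect to a generating set containing $\gamma(\cA)$.
\end{proposition}

The form of the relators is taken from the proof of the cited theorem.

\begin{proposition}[\cite{DGO17,Su20}]\label{prop:filling}
Let $G$ act acylindrically on a hyperbolic graph. Let $g$ be a loxodromic element whose maximal virtually cyclic overgroup is $\langle g\rangle$, and let $\ell\ge1$. For all sufficiently divisible $p$, the normal closure $J$ of $g^p$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every nontrivial element of $J$ moves every vertex by more than $\ell$.
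\item $J$ is free on $\{tg^pt^{-1}:t\in T\}$, for some left transversal $T$ of $\langle g\rangle J$ in $G$.
\end{enumerate}
\end{proposition}

Part (1) belongs to the small cancellation theory of~\cite[Sections~5 and~6]{DGO17}; see also~\cite{Gu14}. Part (2) is the Cohen--Lyndon theorem of B.~Sun~\cite{Su20}, applied to the hyperbolically embedded subgroup $\langle g\rangle$.

\begin{theorem}\label{thm:existence}
For every $k\ge3$ and $L>0$, some normal subgroup $N$ of $B_k$ satisfies both \textup{(DC)} and \textup{(SC$_L$)}.
\end{theorem}

\begin{proof}
Write $B=B_k$ and $P=B/Z(B)$. Let $P^\pm=P\rtimes\Z/2$ be the extension by the mirror automorphism. It is the stabilizer of a puncture in the extended mapping class group of $S_{0,k+1}$.

The graph $\cC_k$, which is the Farey graph if $k=3$, is hyperbolic. The action of $P^\pm$ on it is cobounded, non-elementary and acylindrical~\cite{MM99,Bo08}. Choose a generating set $\cA$ of $P^\pm$ whose Cayley graph is equivariantly quasi-isometric to $\cC_k$. By coboundedness, there is $\ell\ge1$ such that every element that moves some vertex of $\cC_k$ by less than $L$ is conjugate into the $\cA$-ball of radius $\ell$.

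A finite subgroup of $P^\pm$ normalized by $P$ commutes with a power of every Dehn twist. It therefore fixes every curve. Since it also fixes a puncture, it is trivial. Thus $P$ is suitable in $P^\pm$.

\smallskip
\noindent\emph{Step 1: removing the finite quotients.}
Let $V$ be Higman's group, which is infinite and finitely presented and has no nontrivial finite quotient~\cite{Hi51}. Put $G_0=P^\pm*V$, and let $\chi\colon G_0\to\{\pm1\}$ be the nontrivial character that is trivial on $P$ and $V$.

The Cayley graph of $(G_0,\cA\cup V)$ is a tree of copies of the Cayley graph of $(P^\pm,\cA)$ and of complete graphs, glued at single vertices. Hence it is hyperbolic, and the action is acylindrical. A nontrivial finite subgroup normalized by $P$ would fix a unique vertex of the Bass--Serre tree, and so would lie in $P^\pm$. Therefore $P$ is suitable in $G_0$.

Apply Proposition~\ref{prop:hull} with $S=P$ and with the $t_i$ generating $V$. We obtain a quotient $G_1$ of $G_0$, to which $\chi$ descends and into which $V$ injects. The group $P$ maps onto $G_1^+=\ker\chi$, which is suitable.

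Let $S$ be the normal closure of $V$ in $G_1^+$. As an infinite normal subgroup of $G_1^+$, it acts non-elementarily~\cite[Section~7]{Os16}. The maximal finite subgroup of $G_1$ normalized by $S$ is also normalized by $G_1^+$, so it is trivial. Hence $S$ is suitable. Apply Proposition~\ref{prop:hull} to $S$, with the $t_i$ generating $G_1^+$.

The result is an epimorphism from $P^\pm$ onto a finitely presented group $Q^\pm$, injective on the $\cA$-ball of radius $\ell$. The character $\chi$ descends to $Q^\pm$, and its kernel $Q$ is the image of $P$. The group $Q$ is suitable with respect to a generating set containing the image of $\cA$. It is normally generated by the image of $V$, so it has no nontrivial finite quotient.

\smallskip
\noindent\emph{Step 2: a long filling.}
Choose a loxodromic element $g\in Q$ whose maximal virtually cyclic overgroup in $Q^\pm$ is $\langle g\rangle$. Let $J\lhd Q^\pm$ be given by Proposition~\ref{prop:filling}. Then $J\le Q$. Define $f\colon J\to\Z$ on the free basis by $f(tg^pt^{-1})=\chi(t)$.

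Every $q\in Q^\pm$ can be written as $jtg^a$ with $j\in J$ and $t\in T$. Then $f(qg^pq^{-1})=\chi(t)=\chi(q)$. It follows that
\begin{equation}\label{eq:f}
f(qxq^{-1})=\chi(q)f(x)\qquad(q\in Q^\pm,\ x\in J).
\end{equation}

Let $K$ be the preimage of $J$ in $B$, and view $f$ as a homomorphism on $K$. The subgroup $K$ is normal and mirror-invariant. The quotient $B/K=Q/J$ is finitely presented and has no nontrivial finite quotient. The group $K/Z(B)$ meets the $\cA$-ball of radius $\ell$ trivially. By the choice of $\ell$, every element of $K\setminus Z(B)$ moves every vertex of $\cC_k$ by at least $L$.

\smallskip
\noindent\emph{Step 3: removing the center.}
Put
\[
R=\{x\in K:\deg x=f(x)\}.
\]
By~\eqref{eq:f}, both $\deg$ and $f$ are invariant under conjugation by $B$, and both change sign under the mirror automorphism. Thus $R$ is normal and mirror-invariant, and it contains $[K,B]$. It meets $Z(B)$ trivially, since $f$ vanishes there. So $R$ has the property required in (SC$_L$).

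Since $Q$ is perfect, the kernel of $B\to Q$ contains elements of every degree, and $f$ vanishes on this kernel. Hence there is $r\in K$ with $\deg r=f(r)=1$. Put
\[
N=[K,B]\,\langle r\rangle\le R.
\]
This subgroup is normal. It is normally generated by $r$ and the commutators of the $\sigma_i$ with a finite normal generating set of $K$. The group $B/N$ is a perfect central extension of $B/K$, so it has no nontrivial finite quotient. Also, $N\cap[B,B]=[K,B]$ is mirror-invariant.

It remains to prove that $[K,B]\le[N,B]$. Modulo $[N,B]$, the subgroup $N$ is central. So for $x\in K$, the map $b\mapsto[x,b]$ is a homomorphism from $B$ to the abelian group $N/[N,B]$, and it kills $r$. Since $r$ generates the abelianization of $B$, this homomorphism is trivial.
\end{proof}

\section{The antipodal trick}\label{sec:antipodal}

\subsection{Windows and the antipodal subgroup}

Identify each closed hemisphere with the flat unit disc by vertical projection. We use the signs $+$ and $-$ for north and south.

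\begin{definition}[window]
A set $A\subset\Z/2m$ with at least two elements is \emph{admissible} if it contains no pair $\{i,i+m\}$. The \emph{window} $Y_A^\pm$ is a thin regular neighborhood in $S^2$ of the convex hull of $\{p_i:i\in A\}$ in the indicated hemisphere. It is \emph{maximal} if $|A|=m$.
\end{definition}

We choose the neighborhoods so that $Y_A^\pm\subset Y_{A'}^\pm$ for $A\subset A'$, so that $\iota Y_A^\pm=Y_{A+m}^\mp$, and so that every window is disjoint from its antipodal image. We also require that no window contains the midpoint $x$ of $e_1$. If $A$ consists of consecutive indices, then $Y_A^+$ and $Y_A^-$ are isotopic relative to the punctures, since both are isotopic to a neighborhood of an equatorial path.

Fix $3\le k\le m$ and a normal subgroup $N$ of $B_k$. If a disc $Y$ contains exactly $k$ punctures, an orientation-preserving identification $B(Y)\cong B_k$ carries $N$ to a subgroup $N(Y)$, which does not depend on the identification. If $Y$ contains more punctures, let $N(Y)$ be generated by the groups $N(Y_0)$, where $Y_0\subset Y$ ranges over the discs with $k$ punctures. Equivalently, $N(Y)$ is the normal closure in $B(Y)$ of any one of these groups.

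Conjugation by $\iota$ gives an isomorphism $B(Y)\to B(\iota Y)$, which we write as $b\mapsto b^\iota$. Since $\iota$ reverses orientation, it negates the degree.

\begin{definition}[antipodal subgroup]\label{def:H}
The group $H(N)\le E$ is generated by
\[
N(Y)\qquad\text{and}\qquad\{\,b\,b^\iota: b\in[B(Y),B(Y)]\,\},
\]
where $Y$ ranges over the maximal windows.
\end{definition}

Note that $b\mapsto b\,b^\iota$ is a homomorphism, because $B(Y)$ and $B(\iota Y)$ commute.

\subsection{Extending finite quotients}

For the rest of this section, assume that $k\le m-2$ and that $N$ satisfies (DC). Then $N$ contains an element $r$ of degree one, and
\begin{equation}\label{eq:N}
N=[N,B_k]\,\langle r\rangle,\qquad [B_k,B_k]/[N,B_k]\cong B_k/N.
\end{equation}
In particular, $[N,B_k]$ is dense in the group $[B_k,B_k]$.

Moreover, $N(Y)$ is dense in $B(Y)$ for every disc with at least $k$ punctures. Indeed, a finite quotient of $B(Y)/N(Y)$ kills a copy of $B_k$. So it kills one half twist, and hence all of them.

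\begin{lemma}\label{lem:extension}
Let $N_m$ be the normal closure of $N\le B_k$ in $B_m$. Let $\varphi\colon N_m\to F$ be an epimorphism onto a finite group, whose kernel is normal in $B_m$. Then $\varphi$ extends to a homomorphism $B_m\to F$.
\end{lemma}

\begin{proof}
Conjugation gives an action of $B_m$ on $F$. Since $N_m$ is dense, the image of $B_m$ in $\Aut(F)$ equals the image of $N_m$. So the action is by inner automorphisms.

Choose $a_1\in F$ inducing the action of $\sigma_1$. Inductively, let $a_{i+1}$ be the image of $a_i$ under the action of $\sigma_i\sigma_{i+1}$. Since $\sigma_i\sigma_{i+1}$ conjugates $\sigma_i$ to $\sigma_{i+1}$, the element $a_{i+1}$ induces the action of $\sigma_{i+1}$. Therefore
\[
a_{i+1}=(a_ia_{i+1})\,a_i\,(a_ia_{i+1})^{-1},
\]
which is the braid relation.

For commuting $b,c\in B_m$, let $\varepsilon(b,c)$ be the commutator of two elements of $F$ that induce their actions. It lies in the center $Z(F)$ and does not depend on the choices. It is multiplicative in each variable and invariant under simultaneous conjugation. The ordered pairs $(\sigma_i,\sigma_j)$ with $|i-j|\ge2$ are all conjugate, since they correspond to ordered pairs of disjoint arcs. So $\varepsilon(\sigma_i,\sigma_j)$ has a common value $\varepsilon$.

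As $m\ge k+2$, the generator $\sigma_{k+1}$ exists, and it commutes with $B_k$. Its action therefore fixes $\varphi(r)$, which induces the action of $r$. Thus
\[
1=\varepsilon(\sigma_{k+1},r)=\varepsilon^{\deg r}=\varepsilon.
\]
Hence $\sigma_i\mapsto a_i$ defines a homomorphism $\Phi\colon B_m\to F$ that induces the given action.

The map $y\mapsto\Phi(y)^{-1}\varphi(y)$ is a homomorphism $N_m\to Z(F)$, invariant under conjugation by $B_m$. After multiplying all the $a_i$ by the same central element, we may assume that it kills $r$. By~\eqref{eq:N} it then kills $N$, and so it kills $N_m$.
\end{proof}

\begin{theorem}\label{thm:antipodal}
Let $3\le k\le m-2$, and suppose that $N\lhd B_k$ satisfies \textup{(DC)}. Then $H(N)$ is finitely generated and $\widehat{H(N)}\to\widehat E$ is an isomorphism.
\end{theorem}

\begin{proof}
Write $H=H(N)$. For each maximal window $Y$, choose a finite normal generating set of $N(Y)$ that includes an element $r_Y$ of degree one. Every $c\in B(Y)$ has the form $b\,r_Y^e$ with $b\in[B(Y),B(Y)]$. Since $b^\iota$ centralizes $B(Y)$,
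\begin{equation}\label{eq:conj}
c\ \text{ and }\ b\,b^\iota\,r_Y^e\in H\ \text{ act in the same way by conjugation on }B(Y).
\end{equation}
The group $[B_m,B_m]$ is finitely generated~\cite{GL69}. By~\eqref{eq:conj}, the chosen normal generators and finitely many elements $b\,b^\iota$ generate $H$.

Each $N(Y)$ is dense in $B(Y)$, and the groups $B(Y)$ generate $E$. So $H$ is dense in $E$. It remains to extend an arbitrary homomorphism $\varphi\colon H\to F$, with $F$ finite, to $E$.

\smallskip
\noindent\emph{Step 1: local extensions.}
Let $Y$ be a maximal window. By~\eqref{eq:conj}, the kernel of $\varphi|_{N(Y)}$ is normal in $B(Y)$. Lemma~\ref{lem:extension} gives an extension
\[
\Phi_Y\colon B(Y)\to\varphi(N(Y)),
\]
which is unique by density. The images of $\Phi_Y$ and $\Phi_{\iota Y}$ commute, because $N(Y)$ and $N(\iota Y)$ do.

For an admissible pair $\{i,j\}$, let $\sigma_{ij}^\pm$ be the half twist along the chord from $p_i$ to $p_j$ in the indicated hemisphere. Put
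\[
t_{ij}^\pm=\Phi_{Y_A^\pm}(\sigma_{ij}^\pm),
\]
where $A\supset\{i,j\}$ is admissible of size $m$. We claim that this does not depend on $A$. Any two choices are joined by moves that replace one index $a\notin\{i,j\}$ by $a+m$. If $A$ and $A'$ differ by one move, then $Y_0=Y^\pm_{A\cap A'}$ contains $m-1\ge k$ punctures. The two extensions agree with $\varphi$ on $N(Y_0)$, so they agree on $B(Y_0)$. This proves the claim.

Taking $A$ consecutive, we see that $t^+_{i,i+1}=t^-_{i,i+1}$ for all $i\in\Z/2m$. Call this element $t_i$.

\smallskip
\noindent\emph{Step 2: extension to the hemispheres.}
Two adjacent arcs $e_i,e_{i+1}$ lie, up to isotopy, in one maximal window. So $t_i$ and $t_{i+1}$ satisfy the braid relation.

Now let $e_i$ and $e_j$ be disjoint. Choose $a\not\equiv i,j\pmod m$. Removing the interiors of $e_a$ and $e_{a+m}$ splits the equator into two paths, whose neighborhoods are isotopic to maximal windows $Y$ and $\iota Y$. If $e_i$ and $e_j$ lie on the same path, then $t_i$ and $t_j$ commute because $\Phi_Y$ and $\Phi_{\iota Y}$ are homomorphisms. Otherwise they commute because these homomorphisms have commuting images.

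Let $D^\pm$ be slightly enlarged hemispheres. Both groups $B(D^\pm)$ are copies of $B_{2m}$, generated by the half twists $\sigma_i$ along $e_1,\dots,e_{2m-1}$. We have shown that $\sigma_i\mapsto t_i$ defines homomorphisms $\Phi^\pm\colon B(D^\pm)\to F$. We claim that
\begin{equation}\label{eq:chords}
\Phi^\pm(\sigma_{ij}^\pm)=t_{ij}^\pm\qquad(1\le i<j\le2m,\ j-i\ne m).
\end{equation}
This is true for $j-i=1$, and we use induction on $j-i$. Put $l=i+2$ if $j-i=m+1$, and $l=i+1$ otherwise. Then $\{i,l,j\}$ is admissible. The braid group of the window $Y^\pm_{\{i,l,j\}}$ is generated by $\sigma^\pm_{il}$ and $\sigma^\pm_{lj}$, and it contains $\sigma^\pm_{ij}$. By induction, $\Phi^\pm$ agrees on this group with $\Phi_{Y_A^\pm}$, for any admissible $A\supset\{i,l,j\}$ of size $m$. This proves~\eqref{eq:chords}.

Half twists along chords generate the braid group of each window. So $\Phi^\pm$ restricts to $\Phi_Y$ on every maximal window $Y$ of the corresponding hemisphere.

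\smallskip
\noindent\emph{Step 3: closing up the sphere.}
Put $\delta=\sigma_1\cdots\sigma_{2m-1}$ and $\delta'=\sigma_{2m-1}\cdots\sigma_1$, so that $w=\delta\delta'$. The chord from $p_1$ to $p_{2m}$ runs along one side of the path $e_1\cup\dots\cup e_{2m-1}$ in $D^+$, and along the other side in $D^-$. The two half twists $\sigma^\pm_{1,2m}$ are therefore given, in some order, by the words
\[
\delta'\sigma_1\delta'^{-1}\qquad\text{and}\qquad\delta^{-1}\sigma_1\delta.
\]
By~\eqref{eq:chords}, both words take the value $t_{2m}$ under $\sigma_i\mapsto t_i$. Hence the image of $w=\delta\delta'$ commutes with $t_1$. By Lemma~\ref{lem:E}(1), the assignment $\sigma_i\mapsto t_i$ descends to a homomorphism $\Phi\colon E\to F$. Both $\Phi^+$ and $\Phi^-$ factor through $\Phi$. So $\Phi$ restricts to $\Phi_Y$ on every maximal window.

\smallskip
\noindent\emph{Step 4: $\Phi$ extends $\varphi$.}
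The two maps agree on each $N(Y)$. Fix a maximal window $Y$, and compare the homomorphisms
\[
b\mapsto\varphi(b\,b^\iota),\qquad b\mapsto\Phi(b\,b^\iota)
\]
on $[B(Y),B(Y)]$. Let $Y_0\subset Y$ be a disc with $k$ punctures. If $b\in[N(Y_0),B(Y_0)]$, then $b\in N(Y)$, and $b^\iota\in N(\iota Y)$ by the mirror-invariance in (DC). So the two homomorphisms agree at $b$. By~\eqref{eq:N} and density, they agree on $[B(Y_0),B(Y_0)]$.

Since $k\ge3$ and $[B_m,B_m]$ is the normal closure of $\sigma_1\sigma_2^{-1}$, these subgroups generate $[B(Y),B(Y)]$ as $Y_0$ varies. Thus $\Phi$ and $\varphi$ agree on all generators of $H$.
\end{proof}

\section{The properness criterion}\label{sec:proper}

In this section, we find a normal subgroup of $\pi_1\Sigma$ that is preserved by $H(N)$ but not by $\Gamma$.

\begin{theorem}\label{thm:proper}
Let $k\ge3$ and $m/2<k\le 2m/3$. There is $L>0$ such that, whenever $N\lhd B_k$ satisfies \textup{(SC$_L$)}, the image of $H(N)$ in $\Gamma$ is a proper subgroup.
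\end{theorem}

We first set up the tool used in the proof. A \emph{projection system}~\cite{BBF15} consists of a set $\YY$, a constant $\theta$, and functions $d_Y\colon(\YY\setminus\{Y\})^2\to[0,\infty)$ for $Y\in\YY$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item each $d_Y$ is symmetric, satisfies the triangle inequality, and has $d_Y(X,X)\le\theta$;
\item $\min\{d_Y(X,Z),d_X(Y,Z)\}\le\theta$ for distinct $X,Y,Z$;
\item for all $X,Z$, only finitely many $Y$ satisfy $d_Y(X,Z)>\theta$.
\end{enumerate}

\begin{proposition}[{\cite[Theorem~1.6]{CMM21}}]\label{prop:CMM}
Let a group $G$ act on a projection system $\YY$, preserving the functions $d_Y$. There is $L>0$ with the following property. Suppose that subgroups $R_Y$ of the stabilizers of the $Y\in\YY$ satisfy $gR_Yg^{-1}=R_{gY}$ for all $g\in G$, and
\[
d_Y(X,hX)\ge L\qquad(X\ne Y,\ 1\ne h\in R_Y).
\]
Then the group generated by all the $R_Y$ is the free product of a subfamily of them.
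\end{proposition}

Let $\bar\Sigma=\Sigma/\iota$, a projective plane with $m$ punctures. Let $\bar x$ be the image of the point $x$ chosen in Section~\ref{sec:antipodal}. Put
\[
\pi=\pi_1(\Sigma,x)\ \le\ \bar\pi=\pi_1(\bar\Sigma,\bar x).
\]
Let $G$ be the group of isotopy classes of homeomorphisms of $(\bar\Sigma,\bar x)$. It acts on $\bar\pi$ by automorphisms and preserves the orientation subgroup $\pi$. Point pushing defines a homomorphism $\Push\colon\bar\pi\to G$ with
\begin{equation}\label{eq:push}
g\Push(u)g^{-1}=\Push(g(u)).
\end{equation}
It is injective, since $\Push(u)$ acts on the nonabelian free group $\bar\pi$ as conjugation by $u$.

Let $\YY$ be the set of isotopy classes of discs in the projective plane that contain exactly $k$ punctures and miss $\bar x$. Isotopies are relative to the punctures and $\bar x$. The group $G$ acts transitively on $\YY$. We fix a complete hyperbolic metric of finite area on $\bar\Sigma\setminus\{\bar x\}$ and take all boundaries geodesic. Each $\bar Y\in\YY$ lifts to two disjoint discs $Y$ and $\iota Y$. Let $\partial^*\bar Y=\partial Y\cup\iota\partial Y$, a multicurve in the orientable surface $\Sigma\setminus\{x,\iota x\}$.

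\begin{lemma}\label{lem:system}
Suppose that $k>m/2$. For $\bar X,\bar Z\ne\bar Y$, let $d_{\bar Y}(\bar X,\bar Z)$ be the diameter of the subsurface projection of $\partial^*\bar X\cup\partial^*\bar Z$ to the curve graph of a lift $Y$ of $\bar Y$. These functions make $\YY$ a $G$-invariant projection system.
\end{lemma}

\begin{proof}
Distinct $\bar X,\bar Y\in\YY$ share a puncture, since $2k>m$. Given $Y$, choose a lift $X$ that shares a puncture with it. Both discs miss $x$. If their boundaries were disjoint, they would be nested, and hence isotopic because they contain the same number of punctures. Their geodesic boundaries would then coincide, a contradiction. So $\partial X$ and $\partial Y$ cross essentially, and the projection of $\partial^*\bar X$ to $Y$ is nonempty.

The multicurves $\partial^*\bar X$ are invariant under $\iota$, so $d_{\bar Y}$ does not depend on the lift. It is $G$-invariant because homeomorphisms of $\bar\Sigma$ lift to $\Sigma$.

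The projection of a multicurve has uniformly bounded diameter, which gives (P1). For (P2), apply the Behrstock inequality~\cite{Be06} to the overlapping subsurfaces $X$ and $Y$ and the multicurve $\partial^*\bar Z$, which cuts both. It says that the projection of $\partial^*\bar Z$ is uniformly close either to that of $\partial X$ in $Y$, or to that of $\partial Y$ in $X$. Finally, two given curves have projections farther apart than a universal constant in only finitely many subsurfaces~\cite[Section~5]{BBF15}. This gives (P3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
Let $L$ be given by Lemma~\ref{lem:system} and Proposition~\ref{prop:CMM}. It depends only on $k$ and $m$. Let $R\ge N$ be as in (SC$_L$).

Since $R$ is normal and mirror-invariant, it determines a subgroup $R_{\bar Y}\le G$ supported in each $\bar Y\in\YY$, with no choice of orientation. This family is equivariant. A nontrivial element of $R_{\bar Y}$ moves every vertex of the curve graph of $Y$ by at least $L$. So Proposition~\ref{prop:CMM} applies to the normal subgroup $\cN\lhd G$ generated by the family. Some $R_{\bar Y}$ is a free factor of $\cN$, and by transitivity all of them are. Put
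\[
M=\{u\in\bar\pi:\Push(u)\in\cN\},\qquad M_0=M\cap\pi.
\]
By~\eqref{eq:push}, both subgroups are $G$-invariant, hence normal in $\bar\pi$, and
\begin{equation}\label{eq:trivial}
h(u)u^{-1}\in M\qquad(h\in\cN,\ u\in\bar\pi).
\end{equation}
If $R$ is trivial, we first replace it by a nontrivial subgroup with the same properties, which exists by Theorem~\ref{thm:existence}. So we assume $R\ne1$.

The group $\Gamma$ acts on $\pi$ by outer automorphisms, and so it permutes the normal subgroups of $\pi$. We establish three claims.

\smallskip
\noindent(1) \emph{If $u\in M$ is represented by a loop that misses some $\bar Y\in\YY$, then $u=1$.}

The element $\Push(u)\in\cN$ is supported outside $\bar Y$, so it centralizes $R_{\bar Y}$. The centralizer of a nontrivial free factor lies in that factor. Hence $\Push(u)\in R_{\bar Y}$. It acts trivially on the curve graph of $Y$, so it is trivial.

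\smallskip
\noindent(2) \emph{The group $H(N)$ preserves $M_0$.}

A generator $b\,b^\iota$ is represented by a homeomorphism that commutes with $\iota$ and fixes $x$. It acts on $\pi$ as an element of $G$, so it preserves $M_0$.

The remaining generators are products of elements $h\in N(Y)$, where $Y$ is a disc with $k$ punctures contained in a window. Such a disc projects homeomorphically to some $\bar Y\in\YY$. We treat more generally any $h$ in the copy of $R$ in $B(Y)$. Let $\bar h\in R_{\bar Y}$ be the corresponding element.

Join $x$ to $\partial Y$ by an arc whose interior misses $Y\cup\iota Y$. Using this arc, $\pi$ is generated by the loops in $Y$ and the loops outside $Y$. The element $h$ fixes the latter, and it agrees with $\bar h$ on the former. By~\eqref{eq:trivial}, the congruence
\begin{equation}\label{eq:cong}
h(u)\equiv u\pmod{M_0}
\end{equation}
holds for generators $u$ of $\pi$, and hence for all $u\in\pi$. Therefore $h$ preserves $M_0$.

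\smallskip
\noindent(3) \emph{The group $\Gamma$ does not preserve $M_0$.}

Take $Y$ as in (2), and a nontrivial $h$ in the copy of $R$ in $B(Y)$. A braid group acts faithfully on the fundamental group of the punctured disc. So there is a loop $u$ in $Y$ with $v=h(u)u^{-1}\ne1$. By~\eqref{eq:cong} we have $v\in M_0$, and $v$ is freely homotopic into $Y$.

There are $2m-2k\ge k$ punctures outside $Y\cup\iota Y$. Choose a disc $Y'$ with $k$ punctures that misses $Y\cup\iota Y$, and choose $\gamma\in\Gamma$ with $\gamma(Y)=Y'$. The conjugacy class $\gamma(v)$ is represented by a nontrivial loop at $x$ that misses $Y\cup\iota Y$. Its projection misses $\bar Y$. By (1), it does not lie in $M_0$.

\smallskip
The theorem follows from (2) and (3).
\end{proof}

\section{New examples of Grothendieck pairs}\label{sec:examples}

We now combine the previous sections and return from $E$ to the braid groups.

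\begin{theorem}\label{thm:main}
For every $n\ge9$, the braid group $B_n$ has a finitely generated subgroup $H_n$ of infinite index such that $\widehat{H_n}\to\widehat{B_n}$ is an isomorphism. No finite-index subgroup of $B_n$ embeds in $H_n$.
\end{theorem}

\begin{proof}
Put $m=\lceil n/2\rceil\ge5$ and $k=\lfloor m/2\rfloor+1$. Then
\[
3\le k\le m-2,\qquad m/2<k\le2m/3.
\]
Take $L$ from Theorem~\ref{thm:proper}, and then take $N$ from Theorem~\ref{thm:existence}. By Theorem~\ref{thm:antipodal}, the group $H=H(N)$ is finitely generated and $\widehat H\to\widehat E$ is an isomorphism. The image of $H$ in $\Gamma$ is dense and proper, so it has infinite index.

Let $q\colon B_n\to E$ be the homomorphism of Lemma~\ref{lem:E}, and put $H_n=q^{-1}(H)$. If $n=2m-1$, then $q$ is injective with finite-index image. If $n=2m$, then $q$ is surjective with nonabelian free kernel of finite rank. In either case, Lemma~\ref{lem:permanence} shows that $H_n$ is finitely generated and that $\widehat{H_n}\to\widehat{B_n}$ is an isomorphism.

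The composite $B_n\to\Gamma$ kills the center and has finite-index image. Therefore the image of $H_n$ in $B_n/Z(B_n)$ has infinite index. In particular, $H_n$ has infinite index in $B_n$.

Suppose that a finite-index subgroup of $B_n$ embeds in $H_n$. The pure braid group is the direct product of $\Z$ and the pure mapping class group of $S_{0,n+1}$. So some finite-index subgroup $\Lambda$ of $\Mod(S_{0,n+1})$ embeds in $H_n$. Since $\Lambda$ has trivial center, the composite
\[
\Lambda\to H_n\to B_n/Z(B_n)\le\Mod(S_{0,n+1})
\]
is injective. By Bell--Margalit~\cite{BM07}, for a sphere with at least five punctures, every injection of a finite-index subgroup of the mapping class group into the mapping class group is conjugation by a possibly orientation-reversing mapping class. The image of $\Lambda$ therefore has finite index. This contradicts the previous paragraph.
\end{proof}

\begin{corollary}\label{cor:artin}
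The following groups are not Grothendieck rigid.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Finite-index subgroups of $B_n$ for $n\ge9$, including the pure braid groups.
\item Irreducible Artin groups of spherical type and rank at least $9$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), intersect with $H_n$ and apply Lemma~\ref{lem:permanence}(1). The intersection is proper because $H_n$ has infinite index.

An irreducible spherical Artin group of rank $n\ge9$ has type $\mathsf A_n$, $\mathsf B_n$ or $\mathsf D_n$. The first is the braid group $B_{n+1}$. The other two are semidirect products $F_n\rtimes B_n$ and $F_{n-1}\rtimes B_n$, where $F_j$ is free of rank $j$~\cite{CP05}. In particular they are residually finite. Take the preimage of $H_n$ and apply Lemma~\ref{lem:permanence}(2).
\end{proof}

\begin{thebibliography}{BMRS20}

\bibitem[An74]{An74} M.~P. Anderson, \emph{Exactness properties of profinite completion functors}, Topology \textbf{13} (1974).

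\bibitem[BL00]{BL00} H.~Bass and A.~Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. \textbf{151} (2000).

\bibitem[Be06]{Be06} J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006).

\bibitem[BM07]{BM07} R.~W. Bell and D.~Margalit, \emph{Injections of Artin groups}, Comment. Math. Helv. \textbf{82} (2007).

\bibitem[BBF15]{BBF15} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015).

\bibitem[Bo08]{Bo08} B.~H. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. \textbf{171} (2008).

\bibitem[BG04]{BG04} M.~R. Bridson and F.~J. Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. \textbf{160} (2004).

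\bibitem[BMRS20]{BMRS20} M.~R. Bridson, D.~B. McReynolds, A.~W. Reid and R.~Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math. \textbf{192} (2020).

\bibitem[CMM21]{CMM21} M.~Clay, J.~Mangahas and D.~Margalit, \emph{Right-angled Artin groups as normal subgroups of mapping class groups}, Compos. Math. \textbf{157} (2021).

\bibitem[CP05]{CP05} J.~Crisp and L.~Paris, \emph{Artin groups of type B and D}, Adv. Geom. \textbf{5} (2005).

\bibitem[DGO17]{DGO17} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem[DM01]{DM01} O.~T. Dasbach and B.~S. Mangum, \emph{The automorphism group of a free group is not subgroup separable}, in: Knots, braids, and mapping class groups, AMS/IP Stud. Adv. Math. \textbf{24}, 2001.

\bibitem[FV62]{FV62} E.~Fadell and J.~Van Buskirk, \emph{The braid groups of $E^2$ and $S^2$}, Duke Math. J. \textbf{29} (1962).

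\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[GL69]{GL69} E.~A. Gorin and V.~Ya. Lin, \emph{Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids}, Math. USSR-Sb. \textbf{7} (1969).

\bibitem[Gr70]{Gr70} A.~Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. \textbf{2} (1970).

\bibitem[Gu14]{Gu14} V.~Guirardel, \emph{Geometric small cancellation}, in: Geometric group theory, IAS/Park City Math. Ser. \textbf{21}, 2014.

\bibitem[He14]{He14} J.~Hempel, \emph{Some 3-manifold groups with the same finite quotients}, arXiv:1409.3509.

\bibitem[Hi51]{Hi51} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951).

\bibitem[Hu16]{Hu16} M.~Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. \textbf{10} (2016).

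\bibitem[LR11]{LR11} D.~D. Long and A.~W. Reid, \emph{Grothendieck's problem for 3-manifold groups}, Groups Geom. Dyn. \textbf{5} (2011).

\bibitem[MM99]{MM99} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem[Os16]{Os16} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[PT86]{PT86} V.~P. Platonov and O.~I. Tavgen, \emph{Grothendieck's problem on profinite completions of groups}, Soviet Math. Dokl. \textbf{33} (1986).

\bibitem[Su20]{Su20} B.~Sun, \emph{Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems}, J. Algebra \textbf{542} (2020).

\bibitem[Su23]{Su23} H.~Sun, \emph{All finitely generated 3-manifold groups are Grothendieck rigid}, Groups Geom. Dyn. \textbf{17} (2023).

\end{thebibliography}

\end{document}
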